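# Asymptotic stability of small Riemann solutions for hyperbolic–parabolic conservation laws without genuine nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every small Riemann solution of an $n\times n$ hyperbolic–parabolic system of conservation laws is asymptotically stable, provided that genuine nonlinearity fails to at most finite order. Each characteristic family may carry any combination of rarefaction waves and shocks, including shocks that are sonic on one or both sides. The perturbation may oscillate periodically at the two infinities. It need not have zero mass, and its admissible size does not depend on the wave pattern. The solution converges uniformly to the rarefaction waves plus shifted viscous profiles. The proof uses an ansatz in which every level of every wave has its own shift, an entropy estimate for these shifts, and weighted energy estimates.

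## 1. Introduction and main results

Let $f$ and $B$ be smooth near $0\in\mathbb R^n$. We study the large time behavior of solutions to
$$\mathcal L(u):=u_t+f(u)_x-(B(u)u_x)_x=0,\qquad x\in\mathbb R,\ t>0,\tag{1.1}$$
$$u(\cdot,0)=(1-G)(u_-+a_0^-)+G\,(u_++a_0^+)+v_0,\qquad G(x)=\frac1{1+e^{-x}}.\tag{1.2}$$
Here $u_\pm$ are constant states, $a_0^\pm$ are periodic with zero average, and $v_0\in H^3(\mathbb R)$. Write $A=Df$. For a fixed $1\le r\le n$, split vectors as $\xi=(\xi^I,\xi^{II})\in\mathbb R^{n-r}\times\mathbb R^r$. A superscript $\circ$ denotes the value at $u=0$. We assume the following.

**(H1)** $A$ has real eigenvalues $\lambda_1<\dots<\lambda_n$, with right and left eigenvectors $r_i$, $l_i$.

**(H2)** The first $n-r$ rows of $B$ vanish, and (1.1) has the normal form of Kawashima–Shizuta [16]. That is, there is a local diffeomorphism $V=V(u)$, $V(0)=0$, such that for every function $u$,
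$$A_0(V)DV(u)\,\mathcal L(u)=A_0(V)V_t+A_1(V)V_x-\big(0,\ b(V)V^{II}_{xx}+Q(V)[V_x,V_x]\big).\tag{1.3}$$
The matrix $A_0$ is block diagonal, symmetric and positive definite, $A_1$ is symmetric, $b+b^T>0$, and $Q$ is bilinear.

**(H3)** For each $i$, if $B^\circ\xi=0$ and $((A^\circ-\lambda_i^\circ)\xi)^I=0$, then $\xi=0$.

**(H4)** For each $i$ there is $k\ge1$ such that $(r_i\cdot\nabla)^k\lambda_i(0)\ne0$.

Condition (H3) is the usual noncharacteristic condition for viscous profiles, and it is automatic when $r=n$. Genuine nonlinearity is the case $k=1$ of (H4). For analytic $f$, (H4) fails only if $\lambda_i$ is constant on the integral curve of $r_i$ through $0$. Conditions of this type appear in the inviscid theory of Iguchi–LeFloch [10]. Examples include barotropic flow and viscoelasticity, at any hyperbolic state where the pressure or stress has a nonzero derivative of order at least two.

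For small $u_\pm$, the Riemann problem for $u_t+f(u)_x=0$ has a self-similar solution $u^R(x/t)$ made of $n$ wave fans; see Liu [18], Bianchini–Bressan [2] and Bianchini [1]. Its construction is recalled in Lemma 2.1. It has the form
$$u^R(\xi)=u^c(\xi)+\sum_J(u_J^+-u_J^-)\mathbf 1_{\{\xi\ge s_J\}},\tag{1.4}$$
where the continuous function $u^c$ collects the rarefaction waves and the sum is at most countable. Each shock $J$ has a viscous profile $\phi_J$:
$$B(\phi_J)\phi_J'=f(\phi_J)-f(u_J^-)-s_J(\phi_J-u_J^-),\qquad\phi_J(\pm\infty)=u_J^\pm.$$
A shock may be attached to rarefaction waves, and several shocks may have the same speed.

For scalar equations, convergence to such patterns goes back to Il'in–Oleĭnik [11] for convex fluxes. For nonconvex fluxes see Henkin [7]. Huang–Wang–Zhang [8] and Kang–Kwon–Shim [12] developed energy methods for a scalar sonic shock with an attached rarefaction wave.

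For genuinely nonlinear fields of systems, single waves were treated by Matsumura–Nishihara [19], Goodman [5], Szepessy–Xin [22] and Szepessy–Zumbrun [23], and recently in [6, 17]. Kang–Vasseur–Wang [13] proved the stability of patterns containing both shocks and rarefaction waves for the Navier–Stokes equations. Without genuine nonlinearity, Kawashima–Matsumura [15] and Fries [4] treated a single shock. The theory of [2] covers arbitrary fluxes, but requires $B=I$ and data of small total variation. Periodic perturbations of single waves were studied in [9, 24].

Our main result covers all small wave patterns at once. Set
$$\varepsilon:=|u_-|+|u_+|+\|a_0^-\|_{H^6_{\rm per}}+\|a_0^+\|_{H^6_{\rm per}}+\|v_0\|_{H^3}.$$

**Theorem 1.1.** *Assume (H1)–(H4). There is $\varepsilon_0>0$, depending only on the system and the two periods, such that (1.1), (1.2) has a global classical solution whenever $\varepsilon\le\varepsilon_0$. Moreover, there are shifts $X_J(t)=o(\sqrt t)$ such that*
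$$\lim_{t\to\infty}\ \sup_{x\in\mathbb R}\Big|u(x,t)-u^c(x/t)-\sum_J\big(\phi_J(x-s_Jt-X_J(t))-u_J^-\big)\Big|=0.\tag{1.5}$$

The proof also gives a vanishing viscosity limit.

**Theorem 1.2.** *If in addition $a_0^\pm=0$, then $\|u(\cdot,t)-u^R(\cdot/t)\|_{L^2}\le C(1+t)^{1/4}$. Hence the solutions $u^h(x,t)=u(x/h,t/h)$ with viscosity $hB$ satisfy*
$$\|u^h(\cdot,t)-u^R(\cdot/t)\|_{L^2}\le Ch^{1/4}(h+t)^{1/4}.$$

No relation among the strengths of the individual waves is assumed. Linearly degenerate fields are excluded by (H4), and we make no claim about them.

The **main difficulty** is that the waves within one fan need not separate. Sonic profiles decay only algebraically, and the structure of a fan changes under arbitrarily small changes of $u_\pm$. We therefore do not split a fan into its waves. We describe it by one increasing function $R_i(x,t)$, which solves a scalar parabolic equation in which the perturbation moves each level separately. The **key estimate** is Proposition 2.5, which controls the resulting deformation uniformly in time. The entropy of $\partial_xR_i$ diverges like $-\log t$, but (H4) implies that the spreading of the rarefaction waves accounts for all of this divergence.

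Shifts driven by the perturbation are used, for rigid translations, in [13, 17]. The idea of moving the levels of a profile separately is due to Mei–Yuan [20], who minimize over their positions for a single barotropic shock. The functional (3.2) is a version of their cost for the spacing of levels. We also use Goodman's weights [5], an interaction functional of Bony's type [3] (see also [6]), and the interpolation between two periodic solutions from Xin–Yuan–Yuan [24].

## 2. Preliminaries and ansatz

We write $\|\cdot\|$ for the $L^2$ norm. Constants $c,C>0$ depend only on the system and the periods.

Let $H=(DV^TA_0DV)^\circ$. By (1.3), $HA^\circ$ is symmetric, so we may take the $r_j^\circ$ to be $H$-orthonormal. We normalize by $l_j^\circ r_j(u)=1$ and $l_j(u)r_k(u)=\delta_{jk}$. Since $A_0DV\,B\,DV^{-1}=\operatorname{diag}(0,b)$,
$$\sum_j(l_j^\circ\xi)(l_j^\circ B^\circ\xi)=\xi\cdot HB^\circ\xi\ge c|B^\circ\xi|^2,\qquad|B^\circ\xi|\asymp|(DV^\circ\xi)^{II}|.\tag{2.1}$$
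The same identity shows that $B$ has range $\{0\}\times\mathbb R^r$, and that $(A_0DV\xi)^I$ depends only on $\xi^I$. By (H3), $B^\circ r_i^\circ\ne0$, and thus $\beta_i:=l_i^\circ B^\circ r_i^\circ>0$.

The following four lemmas are proved in the appendices.

**Lemma 2.1.** *Let $\varepsilon$ be small. After changing the signs of some pairs $(r_i,l_i)$, there are $\delta_i\in[0,C\varepsilon]$, states $u^0=u_-,u^1,\dots,u^n=u_+$, and functions $S_i,\Phi_i\in W^{2,\infty}(0,\delta_i)$, $\sigma_i\in W^{1,\infty}(0,\delta_i)$ of norm at most $C$, such that $S_i(0)=u^{i-1}$, $S_i(\delta_i)=u^i$, and*
$$\Phi_i\ge0,\qquad\Phi_i(0)=\Phi_i(\delta_i)=0,\qquad\sigma_i'\ge0,\qquad\sigma_i'\Phi_i=0,\tag{2.2}$$
$$f(S_i)'-\sigma_iS_i'=(\Phi_iB(S_i)S_i')',\tag{2.3}$$
$$|S_i|+|S_i'-r_i^\circ|+|\sigma_i-\lambda_i^\circ|+|\Phi_i'|\le C\varepsilon.\tag{2.4}$$

The Riemann solution (1.4) is
$$u^R(\xi)=u_-+\sum_i\int_0^{\delta_i}\mathbf 1_{\{\sigma_i(\tau)\le\xi\}}S_i'(\tau)\,d\tau.\tag{2.5}$$
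Put $\mathcal R_i=\{\Phi_i=0\}$ and $\mathcal S_i=\{\Phi_i>0\}$. Restricting the integrals in (2.5) to $\mathcal R_i$ gives $u^c$. The shocks $J$ are the components of the sets $\mathcal S_i$. On $J$ we have $\sigma_i=s_J$, and by (2.3) the profile is
$$\phi_J=S_i\circ\xi_J^{-1},\qquad\xi_J(\tau)=\int_{\tau_J}^\tau\frac{ds}{\Phi_i(s)},$$
where $\tau_J$ is the midpoint of $J$.

Hypothesis (H4) enters only through the next lemma.

**Lemma 2.2.** *Let $\kappa_i=r_i\cdot\nabla\lambda_i$. Then $\sigma_i'=\kappa_i(S_i)$ a.e. on $\mathcal R_i$. There is $\theta\in(0,1)$, depending only on $f$, such that for $0<\eta\le1$,*
$$\int_{\mathcal S_i}|\log\Phi_i|\,d\tau\le C\delta_i^{1/2},\qquad|\{\tau\in\mathcal R_i:\sigma_i'\le\eta\}|\le C\delta_i^{1/2}\eta^\theta.\tag{2.6}$$

We use Kawashima's energy estimate [14] in the following form.

**Lemma 2.3.** *On the line or a circle, let $|V|+|V_x|+|V_t|$ be uniformly small, and let $W\in C_tH^1$, with $W^{II}\in L^2_tH^2$, solve*
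$$A_0(V)W_t+A_1(V)W_x-(0,b(V)W^{II}_{xx})=F.\tag{2.7}$$
*There is a quadratic functional $\mathcal E$ with $c\|W_x\|^2-C\|W\|^2\le\mathcal E[W]\le C\|W\|_{H^1}^2$ and*
$$\frac d{dt}\mathcal E[W]+c\big(\|W_x\|^2+\|W^{II}_{xx}\|^2\big)\le C\big(\|W_x^{II}\|^2+\|F\|^2+\|F_x^I\|^2\big).\tag{2.8}$$

**Lemma 2.4.** *For small $\varepsilon$, the periodic solutions $u_\pm+a^\pm(x,t)$ of (1.1) with data $u_\pm+a_0^\pm$ are global. They satisfy $\|a^\pm(t)\|_{H^6_{\rm per}}\le C\varepsilon e^{-\alpha t}$, where $\alpha>0$ depends only on the system and the periods.*

Set
$$a=(1-G)a^-+Ga^+,\qquad U^b=(1-G)u_-+Gu_++a,\qquad Y=V(u)-V(U^b).$$
The standard local theory for (1.3) (see [14]) gives a solution with $Y\in C_tH^3$ and $Y^{II}\in L^2_tH^4$. It continues as long as $\|Y\|_{H^3}$ stays bounded and $u$ stays near $0$.

We now define the ansatz $U$ and the perturbation $w$:
$$\hat S=u_-+\sum_i\big(S_i(R_i)-u^{i-1}\big),\quad U=\hat S+a,\quad w=u-U,\quad w_j=l_j(U)w.\tag{2.9}$$
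With a large constant $M_1$, put
$$p_i=\partial_xR_i,\qquad q_i=p_i-\Phi_i(R_i),\qquad m_i=-M_1w_i.$$
The functions $R_i$ solve
$$\partial_tR_i+(\sigma_i(R_i)+m_i)p_i=\beta_i\partial_xq_i,\qquad R_i(\cdot,0)=\delta_iG.\tag{2.10}$$

Given $u$, this is a semilinear parabolic system $\partial_tR_i+c_i\partial_xR_i=\beta_i\partial_x^2R_i$. The drift $c_i=\sigma_i+m_i+\beta_i\Phi_i'$ is a bounded Lipschitz function of $(x,t,R_1,\dots,R_n)$. Thus (2.10) has a classical solution as long as $u$ exists, and $0<R_i<\delta_i$. From $\partial_tp_i+\partial_x(c_ip_i)=\beta_i\partial_x^2p_i$ we get $p_i>0$ and $p_i\in C_tH^1\cap L_t^2H^2$. We write
$$y_i=\frac{\partial_xq_i}{p_i}=\frac{\partial_xp_i}{p_i}-\Phi_i'(R_i).$$
If $\delta_i=0$, we set $R_i=p_i=q_i=y_i=0$.

On an interval $[0,t_1]$ we make the a priori assumption
$$\varepsilon\le\nu,\qquad\|w\|_{H^1}+\|Y_x\|_{H^2}\le\nu.\tag{2.11}$$
It implies $\|u\|_{W^{2,\infty}}+\|u_t\|_\infty\le C\nu$. Two more large constants $M_2,M_3$ appear in Section 3. Constants $C_*$ may depend on $M_1,M_2,M_3$, whereas $c$, $C$ and the constants in $O(\cdot)$ do not. The number $\nu$ is small in terms of $M_1,M_2,M_3$.

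Let $8d=\min_i(\lambda_{i+1}^\circ-\lambda_i^\circ)$, with $d=1$ if $n=1$. For small $\nu$, both $c_i$ and $\sigma_i+m_i$ are within $d$ of $\lambda_i^\circ$. Fix $0<\mu\le1$ with $\mu\max\beta_i\le d$. Comparison with exponentials and local parabolic gradient estimates give
$$\begin{gathered}R_i\le\delta_ie^{\mu(x-\lambda_i^\circ t+2dt)},\qquad\delta_i-R_i\le\delta_ie^{-\mu(x-\lambda_i^\circ t-2dt)},\\ p_i\le C\delta_ie^{-\mu(|x-\lambda_i^\circ t|-2dt)_+}.\end{gathered}\tag{2.12}$$
The same local estimates show that $R_i$ and $p_i$ are uniformly Hölder continuous in $(x,t)$. Write $p=\sum p_i$, $q=(q_i)$, $m=(m_i)$ and $P=p+\varepsilon e^{-\alpha t}\le C\nu$. Then
$$\begin{gathered}|U_x|\le CP,\qquad|U_t|+|U_{xx}|\le C(P+|q_x|),\\|U_{tx}|\le C(P+|q_x|+|q_{xx}|+p|m_x|).\end{gathered}\tag{2.13}$$

We next compute the error $\rho=\mathcal L(U)$. For one fan, (2.3) and (2.10) give
$$\mathcal L(S_i(R_i))=(\beta_i\partial_xq_i-m_ip_i)S_i'-\partial_x\big(B(S_i)S_i'q_i\big).$$
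The interaction of different fans is
$$\mathcal L(\hat S)-\sum_i\mathcal L(S_i(R_i))=\sum_i(A(\hat S)-A(S_i))S_i'p_i-\partial_x\sum_i(B(\hat S)-B(S_i))S_i'p_i.$$
On $\pm x\ge0$, the difference $a-a^\pm$ and its derivatives are $O(\varepsilon e^{-\alpha t-|x|})$, and $\mathcal L(u_\pm+a^\pm)=0$. By Taylor's formula, $\rho-\mathcal L(\hat S)$ and $\partial_x(\rho-\mathcal L(\hat S))^I$ are therefore bounded there by
$$C\varepsilon e^{-\alpha t}\big(e^{-|x|}+|\hat S-u_\pm|+p+|q_x|\big).$$
Define
$$\iota=\sum_ip_i|\hat S-S_i(R_i)|+\sum_{i\ne j}p_ip_j+\varepsilon e^{-\alpha t}\big(e^{-|x|}+p+|\hat S-u_{\operatorname{sgn}x}|\big).$$
By (2.12), $\|\iota\|\le C\varepsilon e^{-ct}$. Since the first $n-r$ rows of $B$ vanish, we obtain
$$\rho=\sum_ip_i\big(M_1w_i+y_i(\beta_i-B^\circ)\big)S_i'+O\big(\varepsilon|q_x|+p\|q\|_\infty+\iota\big),\tag{2.14}$$
$$|\rho^I_x|\le C\big(|q_{xx}|+|q_x|+p|m|+p|m_x|+\iota\big).\tag{2.15}$$

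The dissipation consists of the terms
$$\mathcal G_1=\sum_i\int p_iw_i^2,\quad\mathcal G_2=\sum_{i\ne j}\int p_iw_j^2,\quad\mathcal B=\sum_{j\ne k}\int w_j^2w_k^2,\quad\mathcal Y=\sum_i\int p_iy_i^2,$$
and we set $\mathcal D=\|w_x\|^2+\mathcal G_1+\mathcal G_2+\mathcal B+\mathcal Y$. Since $\int p_i\,dx=\delta_i$,
$$\|q\|_\infty^2+\|q_x\|^2\le C\varepsilon\mathcal Y,\qquad\int P|w|^2\le C(\mathcal G_1+\mathcal G_2+\varepsilon e^{-\alpha t}).\tag{2.16}$$

**Proposition 2.5.** *Under (2.11), for $t\le t_1$,*
$$\int_0^t\mathcal Y\,ds\le CM_1^2\int_0^t\mathcal G_1\,ds+C\varepsilon^{1/2}.$$

**Proposition 2.6.** *The constants $M_1,M_2,M_3,\nu$ can be chosen, independently of $\varepsilon$ and $t_1$, so that (2.11) implies*
$$\sup_{[0,t_1]}\big(\|w\|_{H^1}^2+\|Y_x\|_{H^2}^2\big)+\int_0^{t_1}\mathcal D\,dt\le C_*\varepsilon^{1/2}.$$

Section 3 first derives the theorems from Proposition 2.6. The two propositions are then proved in Sections 3.1 and 3.2, and the lemmas in Appendices A–C.

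## 3. Stability of Riemann solutions

**Proof of Theorems 1.1 and 1.2.** At $t=0$ the norms in (2.11) are $O(\varepsilon)$. Also, (2.11) and (2.12) give $\|Y\|\le C\nu(1+t)^{1/2}$. For small $\varepsilon_0$, Proposition 2.6 and continuity therefore yield a global solution which satisfies (2.11) and $\int_0^\infty\mathcal D\,dt<\infty$.

By the Sobolev inequality and (2.16), $\|w\|_\infty^4$ and $\|q\|_\infty^2$ are integrable in time. Both are uniformly continuous in time, so
$$\|w(t)\|_\infty+\|q(t)\|_\infty+\|a(t)\|_\infty\to0.$$
It remains to identify the limit of $\hat S$.

Define $X_i(\tau,t)$ by $R_i(X_i,t)=\tau$. Then $\partial_tX_i=\sigma_i+m_i-\beta_iy_i$ and $d\tau=p_i\,dx$. For $t>t_0$ it follows that
$$\int_0^{\delta_i}|X_i(\tau,t)-X_i(\tau,t_0)-\sigma_i(\tau)(t-t_0)|^2d\tau\le C_*t\int_{t_0}^\infty\mathcal D\,ds.$$
By (2.12), $X_i(\cdot,t_0)\in L^2$. Hence
$$\|X_i(\cdot,t)-t\sigma_i\|_{L^2(0,\delta_i)}\ \text{ is at most }C_*(1+t)^{1/2}\text{ and is }o(\sqrt t).\tag{3.1}$$
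We have
$$\hat S(x,t)=u_-+\sum_i\int_0^{\delta_i}\mathbf 1_{\{X_i(\tau,t)\le x\}}S_i'\,d\tau.$$
Comparison with (2.5) gives $\|\hat S-u^R(\cdot/t)\|_{L^1}\le C_*(1+t)^{1/2}$. This difference is bounded, so Theorem 1.2 follows.

For a shock $J\subset\mathcal S_i$, set $X_J(t)=X_i(\tau_J,t)-s_Jt$. Define
$$X_i^\sharp=s_Jt+X_J(t)+\xi_J(\tau)\ \text{ on }J,\qquad X_i^\sharp=t\sigma_i(\tau)\ \text{ on }\mathcal R_i.$$
Since $\partial_\tau X_i=1/(\Phi_i+q_i)$, we have $X_i-X_i^\sharp\to0$ uniformly on compact subsets of $\mathcal S_i$. Together with (3.1), this gives $X_J=o(\sqrt t)$.

The pattern in (1.5) is obtained from the formula for $\hat S$ by replacing $X_i$ with $X_i^\sharp$. It thus suffices to show that the set of $\tau$ for which $x$ lies between $X_i$ and $X_i^\sharp$ has measure tending to zero, uniformly in $x$.

On a compact subset of $\mathcal S_i$ this follows from $X_i-X_i^\sharp\to0$ and $\partial_\tau X_i^\sharp\ge c$. Such subsets exhaust $\mathcal S_i$ in measure. On $\mathcal R_i$, for any $\eta>0$, the set lies in
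$$\{|X_i/t-\sigma_i|>\eta\}\cup\{\tau\in\mathcal R_i:|\sigma_i-x/t|\le\eta\}.$$
The measure of the first set tends to zero by (3.1). Since $\sigma_i'>0$ a.e. on $\mathcal R_i$, the level sets of $\sigma_i$ in $\mathcal R_i$ are null. So the measure of the second set tends to zero with $\eta$, uniformly in $x/t$. This proves (1.5). ∎

### 3.1. Shifts of the levels

We prove Proposition 2.5. Fix a family with $\delta_i>0$ and drop its index throughout this subsection. Put
$$T=1+t,\qquad\mathcal Z(t)=\int_0^t\!\!\int p(y^2+m^2)\,dx\,ds,\qquad\varrho(\tau)=\min(\tau,\delta-\tau).$$

*Step 1. Two identities.* Let
$$\mathcal P(t)=\int\big(p\log p+\Phi(R)\big)\,dx.\tag{3.2}$$
Then $\mathcal P'=-\int yR_t$, and $R_t=p(\beta y-\sigma-m)$. By (2.2), $\int\sigma(R)q_x=-\int\sigma'(R)p^2$. Therefore
$$\mathcal P'=-\beta\int py^2-\int\sigma'(R)p^2+\int pmy,\qquad\mathcal P(0)\le C\delta.\tag{3.3}$$
The calculation is justified by replacing $\log p$ with $\log(p+\eta)$ and letting $\eta\to0$. Indeed, $p$ decays exponentially and solves a Fokker–Planck equation with bounded drift, so $\int p_x^2/p$ is locally integrable in time.

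Next let $\chi\ge0$ be Lipschitz on $[0,\delta]$ and vanish at both ends. Then
$$\frac d{dt}\int\chi(R)\,dx=\int_0^\delta\chi\sigma'\,d\tau+\int\chi'(R)\,p\,(\beta y-m)\,dx.$$
Integration in time and the Cauchy–Schwarz inequality give
$$\int\chi(R(x,t))\,dx\le T\int_0^\delta\chi\sigma'\,d\tau+C\|\chi'\|_\infty\big(\delta+(\delta T\mathcal Z)^{1/2}\big).\tag{3.4}$$

*Step 2. A lower bound for $\mathcal P$.* Use $p\log p\ge p\log\psi-\psi$ with $\psi=\Phi(R)+\varrho(R)/T$. This yields
$$\mathcal P\ge\int_{\mathcal S}\log\Phi\,d\tau+\int_{\mathcal R}\log\frac\varrho T\,d\tau-\frac1T\int\varrho(R)\,dx.$$
By (2.6), and (3.4) with $\chi=\varrho$,
$$\mathcal P(t)\ge-|\mathcal R|\log T-C\delta^{1/2}(1+\mathcal Z^{1/2}).\tag{3.5}$$

*Step 3. The rarefaction waves produce the same logarithm.* Fix $t$, and choose
$$\eta=T^{-1/8},\qquad\chi=\frac{\min(1,\varrho/\eta)}{|\kappa(S)|+\eta}.$$
Then $\|\chi'\|_\infty\le CT^{1/4}$ and $0\le\sigma'\chi\le1$. At almost every point of $\mathcal R$ with $\varrho\ge\eta$ and $\sigma'\ge\sqrt\eta$, we have $1-\sigma'\chi\le\sqrt\eta$. Lemma 2.2 thus gives
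$$\int_{\mathcal R}\big(1-\sqrt{\sigma'\chi}\big)^2d\tau\le\min(\delta,2\eta)+C\delta^{1/2}\eta^{\theta/2}+\delta\sqrt\eta\le C\delta^{1/2}T^{-\theta/16}.$$
Integrate the pointwise inequality $\sigma'p^2\ge2p\sqrt{\sigma'\chi}/T-\chi/T^2$ and apply (3.4). Since $\sigma'=0$ on $\mathcal S$,
$$\begin{aligned}\int\sigma'(R)p^2dx&\ge\frac1T\int_{\mathcal R}\big(2\sqrt{\sigma'\chi}-\sigma'\chi\big)d\tau-CT^{-7/4}\big(\delta+(\delta T\mathcal Z)^{1/2}\big)\\&\ge\frac{|\mathcal R|}T-C\delta^{1/2}T^{-1-\theta/16}(1+\mathcal Z^{1/2}).\end{aligned}\tag{3.6}$$

*Step 4. Conclusion.* Integrate (3.3) and insert (3.5) and (3.6), noting that $\mathcal Z$ is nondecreasing. The terms $|\mathcal R|\log T$ cancel, and we get
$$\beta\int_0^t\!\!\int py^2\le\int_0^t\!\!\int pmy+C\delta^{1/2}\big(1+\mathcal Z(t)^{1/2}\big).$$
Young's inequality gives $\mathcal Z(t)\le C\int_0^t\!\int pm^2+C\delta^{1/2}$. Summing over the families proves Proposition 2.5. ∎

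### 3.2. Convergence to the ansatz

We assume (2.11), and write $\mathrm{Err}$ for any quantity bounded by $C_*(\sqrt\nu\,\mathcal D+\varepsilon e^{-ct})$.

#### 3.2.1. Weighted energy estimate

The perturbation satisfies
$$w_t+(A(U)w)_x+N_x-\Xi_x=-\rho,\tag{3.7}$$
where $N=f(u)-f(U)-A(U)w$ and $\Xi=B(u)u_x-B(U)U_x=B(u)w_x+O(P|w|)$.

We first treat the cubic terms. Let $\varpi=\sum_{j\ne k}|w_jw_k|$, and define
$$\Theta_{jk}(U,s)=s\,l_j(U)\big(A(U+sr_j(U))-A(U)\big)r_k(U)=O(s^2).$$
Since $N_x=(A(u)-A(U))w_x+O(P|w|^2)$,
$$w_jl_jN_x=\sum_k\Theta_{jk}(U,w_j)\,\partial_xw_k+O(\varpi|w_x|+P|w|^3).$$
For $k\ne j$, the term $w_k\partial_x\Theta_{jk}$ has the size of this remainder. Hence
$$w_jl_jN_x=\partial_xC_j+O(\varpi|w_x|+P|w|^3),\qquad C_j=\int_0^{w_j}\Theta_{jj}\,ds+\sum_{k\ne j}\Theta_{jk}w_k.$$

Multiplying (3.7) by $w_jl_j(U)$ and using (2.13), we obtain
$$\partial_t\frac{w_j^2}2+\partial_x\Big(\lambda_j(U)\frac{w_j^2}2+K_j\Big)=Z_j,\tag{3.8}$$
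where $K_j=C_j-w_jl_j\Xi$ and
$$|K_j|\le C|w_j|\big(|w_j||w|+|w_x|+P|w|\big),\tag{3.9}$$
$$Z_j=-\partial_x(w_jl_j)\,\Xi-w_jl_j\rho+O\big((P+|q_x|)|w|^2+\varpi|w_x|\big).$$
By (2.4) and the choice of $\beta_i$,
$$l_jS_i'=\delta_{ij}+O(\varepsilon),\qquad l_i(\beta_i-B^\circ)S_i'=O(\varepsilon).$$
So (2.14) and (2.16) give
$$Z_j=-(l_j^\circ w_x)(l_j^\circ B^\circ w_x)-M_1p_jw_j^2+O\Big(p|w|^2+\sum_{i\ne j}p_i|y_i||w_j|+\varpi|w_x|\Big)+\tilde Z_j,\tag{3.10}$$
with $\|\tilde Z_j\|_{L^1}=\mathrm{Err}$. In particular, $\|Z_j\|_{L^1}\le C_*(\mathcal D+\varepsilon e^{-ct})$.

Let $I_k=\int_{-\infty}^xw_k^2$, and introduce
$$\omega_j=1+\sum_{k\ne j}\operatorname{sgn}(k-j)\,(M_2R_k+M_3I_k),\qquad E_0=\frac12\sum_j\int\omega_jw_j^2.$$
Then $|\omega_j-1|\le C_*\nu$, and (3.8) gives
$$E_0'=\sum_j\int\Big(\frac{w_j^2}2(\partial_t+\lambda_j\partial_x)\omega_j+K_j\partial_x\omega_j+\omega_jZ_j\Big).$$
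By (2.10) and (3.8),
$$\begin{aligned}(\partial_t+\lambda_j\partial_x)R_k&=(\lambda_j-\sigma_k-m_k)p_k+\beta_kp_ky_k,\\(\partial_t+\lambda_j\partial_x)I_k&=(\lambda_j-\lambda_k)w_k^2-2K_k+2\int_{-\infty}^xZ_k.\end{aligned}$$
After multiplication by $\operatorname{sgn}(k-j)$, the first terms on the right are at most $-2dp_k$ and $-2dw_k^2$.

The other terms contribute $\mathrm{Err}$. Indeed, for $j\ne k$, (3.9) shows that
$$w_j^2p_k|y_k|+w_j^2|K_k|+|K_j\partial_x\omega_j|\le C_*\sqrt\nu\,\big(|w_x|^2+P|w|^2+\varpi^2+p_ky_k^2\big),$$
and the nonlocal term is at most $C_*\|w\|^2\|Z_k\|_{L^1}$. Using (2.1) and (3.10), we conclude that
$$\begin{aligned}E_0'+c\|B^\circ w_x\|^2&+M_1\mathcal G_1+dM_2\mathcal G_2+dM_3\mathcal B\\&\le C\big(\mathcal G_1+\mathcal G_2+\sqrt{\mathcal G_2\mathcal Y}+\sqrt{\mathcal B}\,\|w_x\|\big)+\mathrm{Err}.\end{aligned}\tag{3.11}$$

#### 3.2.2. Estimates of derivatives

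From (2.10) and $\sigma_i'\Phi_i=0$,
$$\partial_tq_i+c_i\partial_xq_i-\beta_i\partial_x^2q_i=-\sigma_i'p_iq_i-p_i\partial_xm_i.$$
Multiply by $-\partial_x^2q_i$, and use (2.16) and $|m_x|\le C_*(|w_x|+P|w|)$. This gives
$$\frac d{dt}\|q_x\|^2+c\|q_{xx}\|^2\le\mathrm{Err}.\tag{3.12}$$

Let $V=V(u)$, $\bar V=V(U)$ and $W=V-\bar V$. By (1.3), $W$ solves (2.7) with
$$\begin{aligned}F={}&-A_0(\bar V)DV(U)\rho-(A_0(V)-A_0(\bar V))\bar V_t-(A_1(V)-A_1(\bar V))\bar V_x\\&+\big(0,\ (b(V)-b(\bar V))\bar V^{II}_{xx}+Q(V)[V_x,V_x]-Q(\bar V)[\bar V_x,\bar V_x]\big).\end{aligned}\tag{3.13}$$
The component $F^I$ involves $\rho$ only through $\rho^I$. Since $|w|+|w_x|\le C\nu$, (2.13)–(2.15) give
$$|F|+|F^I_x|\le C|q_{xx}|+C_*\big(\nu|w_x|+P|w|+|q_x|+p\|q\|_\infty+\iota\big).$$
Thus $\|F\|^2+\|F_x^I\|^2\le C\|q_{xx}\|^2+\mathrm{Err}$. Also $W_x=DV^\circ w_x+O(\nu|w_x|+P|w|)$. Let $E_1=\mathcal E[W]+C\|q_x\|^2$ with $C$ large. Then (2.1), (2.8) and (3.12) yield
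$$E_1'+c\|w_x\|^2\le C\|B^\circ w_x\|^2+\mathrm{Err}.\tag{3.14}$$

The ansatz has limited regularity, so we estimate the higher derivatives through $Y$. It solves (2.7) with the source (3.13), in which $U$ and $\rho$ are replaced by $U^b$ and $\mathcal L(U^b)$. We use three facts:

- $\|\mathcal L(U^b)\|_{H^3}\le C\varepsilon$, by Lemma 2.4.
- The derivatives of $U^b$ that occur are $O(\varepsilon e^{-|x|}+\varepsilon e^{-\alpha t})$. Since $\|Y\|\le C\nu(1+t)^{1/2}$ and $\|Y\|_\infty\le C\nu$, their products with $Y$ are $O(\varepsilon)$ in $L^2$.
- $A_0$ is block diagonal, and the equation for $Y_t^I$ contains no second derivative.

By the product rule, $\partial_xY$ and $\partial_x^2Y$ therefore solve (2.7) with $\|F\|+\|F_x^I\|\le C(\varepsilon+\nu\|Y_x\|_{H^2})$.

Put $E_2=\mathcal E[Y_x]+\mathcal E[Y_{xx}]$. Apply (2.8) and the interpolation inequality
$$\|Y^{II}_{xx}\|_{H^1}^2\le\eta\|\partial_x^4Y^{II}\|^2+C_\eta\|Y_x\|^2.$$
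We get $E_2'+cE_2\le C(\|Y_x\|^2+\varepsilon^2)$. Interpolation also gives $E_2\ge c\|Y_x\|_{H^2}^2-C\|Y_x\|^2$. Finally, $\|Y_x\|\le C(\|w_x\|+\varepsilon)$, because $\|p\|\le C\varepsilon$. Hence
$$\sup_{[0,t_1]}\|Y_x\|_{H^2}^2\le C\Big(\varepsilon^2+\sup_{[0,t_1]}\|w_x\|^2\Big).\tag{3.15}$$

#### 3.2.3. Proof of Proposition 2.6

Let $E=E_0+c_0E_1$, with $c_0>0$ small and independent of $M_1,M_2,M_3$. Then $E\ge c\|w\|_{H^1}^2$ and $E(0)\le C\varepsilon^2$. The term $\|B^\circ w_x\|^2$ in (3.14) is absorbed by (3.11).

Fix $M_1$ and $M_3$ large. By Young's inequality, for all large $M_2$,
$$E'+c\|w_x\|^2+\frac{M_1}2\mathcal G_1+\mathcal G_2+\mathcal B\le\frac C{M_2}\mathcal Y+\mathrm{Err}.$$
Integrate in time and apply Proposition 2.5. Fix $M_2$ so large that the resulting coefficient $CM_1^2/M_2$ of $\int\mathcal G_1$ is at most $M_1/4$. A second use of Proposition 2.5 gives
$$\|w(t)\|_{H^1}^2+\int_0^t\mathcal D\,ds\le C_*\varepsilon^{1/2}+C_*\sqrt\nu\int_0^t\mathcal D\,ds.$$
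Choose $\nu$ small enough to absorb the last term. Together with (3.15), this proves the proposition. ∎

## Appendix A. Proof of Lemma 2.1

We follow the center manifold construction of [1, 2]. Fix $i$ and write $l=l_i^\circ$.

Let $(u,\sigma)$ be near $(0,\lambda_i^\circ)$ and let $z\in\{0\}\times\mathbb R^r$. By (H3), the equations $B\xi=z$, $((A-\sigma)\xi)^I=0$ have a unique solution $\xi=L(u,\sigma)z$. Traveling waves solve
$$u'=Lz,\qquad z'=(A-\sigma)Lz,\qquad\sigma'=0.$$
At $(0,\lambda_i^\circ)$, the kernel of $(A-\sigma)L$ is spanned by $B^\circ r_i^\circ$, and $l$ annihilates its range. Since $\beta_i\neq0$, the eigenvalue $0$ is simple.

There is no other eigenvalue on the imaginary axis. Indeed, if $(A^\circ-\lambda_i^\circ)\xi=\mathrm i\omega B^\circ\xi$ with $\omega\ne0$ real, then $\operatorname{Re}(\bar\xi\cdot HB^\circ\xi)=0$, and so $z=B^\circ\xi=0$.

Thus there is a center manifold, of any prescribed finite smoothness, with coordinates $(u,\Psi,\sigma)$, where $\Psi=lz$. It contains the equilibria $z=0$, so it has the form $z=\Psi\zeta(u,\Psi,\sigma)$ with $l\zeta=1$. Set
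$$\gamma=lL\zeta,\qquad\tilde r=L\zeta/\gamma,\qquad h=l(A-\sigma)\tilde r.$$
At $(0,0,\lambda_i^\circ)$ we have $\gamma=1/\beta_i$ and $\tilde r=r_i^\circ$. On the manifold, $u'=\gamma\Psi\tilde r$ and $\Psi'=\gamma\Psi h$. Its invariance, extended to $\Psi=0$ by continuity, gives
$$(A-\sigma)\tilde r=h\zeta+\Psi(D_u\zeta\,\tilde r+h\,\partial_\Psi\zeta).\tag{A.1}$$

Let $|\bar u|+\delta\le C\varepsilon$. To a continuous triple $(S,\Psi,\sigma)$ on $[0,\delta]$, with values near $(0,0,\lambda_i^\circ)$, associate
$$\check S=\bar u+\int_0^\tau\tilde r(S,\Psi,\sigma),\qquad\check\Psi=g-\operatorname{conv}g,\qquad\check\sigma=(\operatorname{conv}g)'.$$
Here $g=lf(\check S)$, and $\operatorname{conv}g$ is its convex envelope. The map $g'\mapsto(\operatorname{conv}g)'$ preserves continuity, is nonexpansive in $L^\infty$, and does not increase Lipschitz constants. Moreover,
$$g'=\lambda_i^\circ+l\big(A(\check S)-A^\circ\big)\tilde r(S,\Psi,\sigma).$$
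So the map on triples is a contraction in $L^\infty$ with ratio $O(\varepsilon)$. It turns a Lipschitz bound $\Lambda$ into $C+C\varepsilon\Lambda$. Its fixed point is therefore uniformly Lipschitz and satisfies
$$S'=\tilde r,\quad\Psi'=h,\quad\Psi\ge0,\quad\Psi(0)=\Psi(\delta)=0,\quad\sigma'\ge0,\quad\sigma'\Psi=0.$$

Put $\Phi=\gamma\Psi$. Then $\Phi BS'=\Psi\zeta$, and (A.1) is (2.3). Since $\sigma'\Psi=0$, the derivative $\Phi'$ is a $C^1$ function of $(S,\Psi,\sigma)$, which vanishes at $(0,0,\lambda_i^\circ)$. The stated regularity, (2.2) and (2.4) follow.

The end state $S(\delta)=\bar u+\delta r_i^\circ+O(\varepsilon\delta)$ is continuous in $(\bar u,\delta)$, by compactness and uniqueness of the fixed point. Using $(-r_i,-l_i)$ extends this map to negative $\delta$. Compose the $n$ maps, starting from $u_-$. Brouwer's theorem gives parameters of size $O(|u_+-u_-|)$ for which the last state is $u_+$. ∎

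## Appendix B. Proof of Lemma 2.2

Keep the notation of Appendix A, and let $k$ be as in (H4). We use the elementary fact that if $|\varphi^{(j)}|\ge c$ on an interval, with $j\ge1$, then
$$|\{|\varphi|\le\eta\}|\le C\eta^{1/j}.\tag{B.1}$$
Applying the left eigenvectors $l_j(u)$ to (A.1) gives
$$|\tilde r-r_i(u)|+|\sigma-\lambda_i(u)|\le C(|h|+|\Psi|),\qquad h=\vartheta_1(\lambda_i(u)-\sigma)+\vartheta_2\Psi,\tag{B.2}$$
where $\vartheta_1,\vartheta_2$ are $C^1$ and $\vartheta_1$ is close to $1$.

*Step 1. A single wave.* On an interval contained in $\mathcal R$ we have $\Psi=h=0$. There $S'=r_i(S)$, $\sigma'=\kappa_i(S)$ and $|\sigma^{(k)}|\ge c$.

On a shock interval, $\sigma$ is constant and $(S,\Psi)$ solves $S'=\tilde r$, $\Psi'=h$. Consider the solution of this system starting from $(0,0,\lambda_i^\circ)$. If it satisfied $\Psi=O(\tau^{k+2})$, then $h=O(\tau^{k+1})$. By (B.2), $\lambda_i-\lambda_i^\circ$ would then be $O(\tau^{k+1})$ along the integral curve of $r_i$, contrary to (H4). So $\Psi^{(j)}(0)\ne0$ for some $1\le j\le k+1$. Since $\Psi^{(j)}$ is a continuous function of $(S,\Psi,\sigma)$, we have $|\Psi^{(j)}|\ge c$ on every shock interval.

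By (B.1), for an interval $J$ of either kind and $0<\eta\le1$, the set $\{\sigma'\le\eta\}$, respectively $\{\Phi\le\eta\}$, meets $J$ in measure at most
$$\min\big(|J|,C\eta^{1/(k+1)}\big)\le C|J|^{1/2}\eta^{1/(2k+2)}.\tag{B.3}$$
Integration over $\eta=e^{-s}$ gives $\int_J|\log\Phi|\le C|J|^{1/2}$ on a shock interval.

It remains to cover $[0,\delta]$, up to a null set, by intervals of these two kinds with
$$\sum|J|^{1/2}\le C\delta^{1/2}.\tag{B.4}$$

*Step 2. The location of the shocks.* Let $I\subset[0,\delta]$ be an interval of length $\ell$ with end points in $\mathcal R$. Let $\Gamma$ be the integral curve of $r_i$ which agrees with $S$ at the left end point. Put $\varphi=\kappa_i(\Gamma)$ and $e=\sup_I|h|$.

On $I$ we have $\Psi\le\ell e$. By (B.2) and Gronwall's inequality, $|S-\Gamma|\le C\ell e$. Differentiating the identity in (B.2) on a shock interval $J\subset I$ gives
$$h'=\vartheta_1\varphi+O(e).$$
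The function $h=\Psi'$ vanishes somewhere in each $J$, and everywhere on $\mathcal R\cap(0,\delta)$. Hence $e\le C\ell(\sup_I|\varphi|+e)$, and so $e\le C\ell\sup_I|\varphi|$.

If $\bar J\subset(0,\delta)$, then $h$ vanishes at both ends of $J$, and $h'$ has a zero in $J$. Every such $J$ therefore meets
$$Z=\{\tau\in I:|\varphi|\le C\ell\sup\nolimits_I|\varphi|\}.$$

Since $|\varphi^{(k-1)}|\ge c$, we have $\sup_I|\varphi|\ge c\ell^{k-1}$. The Taylor polynomial $\pi$ of $\varphi$ of degree $k-1$ differs from $\varphi$ by $O(\ell^k)$. Thus $Z\subset\{|\pi|\le C\ell\sup_I|\pi|\}$. By the Remez inequality, this last set consists of at most $k$ intervals of length at most $C\ell^{1+1/k}$. Call these intervals *short*.

*Step 3. Iteration.* Remove from $I$ the shock intervals that contain an end point of a short interval or touch $\{0,\delta\}$. Cut what remains at the other end points of the short intervals. This divides $I$ into at most $N_0$ pieces, where $N_0$ depends only on $k$. By Step 2, each piece is a shock interval, an interval in $\mathcal R$, or a subinterval of a short interval with end points in $\mathcal R$.

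Start from $[0,\delta]$ and repeat the construction on the pieces of the third kind. After $j$ steps there are at most $N_0^j$ such pieces, each of length at most $\delta(C\delta^{1/k})^j$. For small $\delta$, their total length tends to zero, and the intervals of the first two kinds satisfy (B.4). Summing (B.3) and the logarithmic bound proves the lemma. ∎

## Appendix C. Proofs of Lemmas 2.3 and 2.4

**Proof of Lemma 2.3.** Let $\nu$ bound $|V|+|V_x|+|V_t|$. By Friedrichs' mollifiers we may calculate as if $W$ were smooth. Multiply (2.7) by $-W_{xx}$, and use the symmetry of $A_0,A_1$ and $|W_t|\le C(|W_x|+|W_{xx}^{II}|+|F|)$. This gives
$$\frac d{dt}\int A_0W_x\cdot W_x+c\|W^{II}_{xx}\|^2\le C\big(\nu\|W_x\|^2+\|F\|^2+\|F_x^I\|\|W_x\|\big).$$

Since $B^\circ r_i^\circ\ne0$, no eigenvector $\xi$ of $(A_0^\circ)^{-1}A_1^\circ$ has $\xi^{II}=0$. By Shizuta–Kawashima [21], there is then a constant matrix $K$ such that $KA_0^\circ$ is skew-symmetric and $KA_1^\circ\xi\cdot\xi\ge c|\xi|^2-C|\xi^{II}|^2$. Freezing the coefficients of (2.7) at $0$, we obtain
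$$\frac d{dt}\int KA_0^\circ W\cdot W_x+c\|W_x\|^2\le C\big(\|W_x^{II}\|^2+\|W_{xx}^{II}\|^2+\|F\|^2\big).$$
Add a small multiple of this inequality to the first one. ∎

**Proof of Lemma 2.4.** Write $a$ for $a^\pm$, which has zero average for all time. Suppose that $|u_\pm|+\|a\|_{H^6}\le\nu$. Multiplying (1.1) by $Ha$, and using (2.1) and the Poincaré inequality, gives
$$\frac d{dt}\int Ha\cdot a+c\|V_x^{II}\|^2\le C\nu\|V_x\|^2.$$
For $0\le j\le5$, the function $W_j=\partial_x^j(V-V(u_\pm))$ solves (2.7) with $\|F\|+\|F_x^I\|\le C\nu\|V_x\|_{H^5}$. For small fixed $\eta>0$, the functional
$$E=\int Ha\cdot a+\sum_{j=0}^5\eta^{j+1}\mathcal E[W_j]$$
is equivalent to $\|a\|_{H^6}^2$. In (2.8), each term $\|\partial_xW_j^{II}\|^2$ is absorbed by the dissipation at the preceding order. For small $\nu$ we get $E'\le-c\|V_x\|_{H^5}^2\le-cE$. Local existence and continuity complete the proof. ∎

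## References

1. S. Bianchini, *On the Riemann problem for non-conservative hyperbolic systems*, Arch. Ration. Mech. Anal. 166 (2003).
2. S. Bianchini and A. Bressan, *Vanishing viscosity solutions of nonlinear hyperbolic systems*, Ann. of Math. 161 (2005).
3. J.-M. Bony, *Solutions globales bornées pour les modèles discrets de l'équation de Boltzmann, en dimension 1 d'espace*, Journées Équations aux dérivées partielles (1987).
4. C. Fries, *Stability of viscous shock waves associated with non-convex modes*, Arch. Ration. Mech. Anal. 152 (2000).
5. J. Goodman, *Nonlinear asymptotic stability of viscous shock profiles for conservation laws*, Arch. Ration. Mech. Anal. 95 (1986).
6. M. He, F. Huang, L. Liu and L. Xu, *Asymptotic stability and $L^p$ time-decay rates of rarefaction waves for systems of viscous conservation laws*, arXiv:2611.03732.
7. G. M. Henkin, *Asymptotic structure for solutions of the Cauchy problem for Burgers type equations*, J. Fixed Point Theory Appl. 1 (2007).
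8. F. Huang, Y. Wang and J. Zhang, *Time-asymptotic stability of composite waves of degenerate Oleinik shock and rarefaction for non-convex conservation laws*, Math. Ann. (2025).
9. F. Huang and Q. Yuan, *Stability of large-amplitude viscous shock under periodic perturbation for 1-d isentropic Navier–Stokes equations*, Comm. Math. Phys. 387 (2021).
10. T. Iguchi and P. G. LeFloch, *Existence theory for hyperbolic systems of conservation laws with general flux-functions*, Arch. Ration. Mech. Anal. 168 (2003).
11. A. M. Il'in and O. A. Oleĭnik, *Asymptotic behavior of solutions of the Cauchy problem for some quasilinear equations for large values of time*, Mat. Sb. 51 (1960).
12. M.-J. Kang, B. Kwon and W. Shim, *Uniform stability of degenerate Oleinik shock and rarefaction waves under large perturbations*, arXiv:2609.26351.
13. M.-J. Kang, A. Vasseur and Y. Wang, *Time-asymptotic stability of composite waves of viscous shock and rarefaction for barotropic Navier–Stokes equations*, Adv. Math. 419 (2023).
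14. S. Kawashima, *Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics*, Thesis, Kyoto University (1983).
15. S. Kawashima and A. Matsumura, *Stability of shock profiles in viscoelasticity with non-convex constitutive relations*, Comm. Pure Appl. Math. 47 (1994).
16. S. Kawashima and Y. Shizuta, *On the normal form of the symmetric hyperbolic-parabolic systems associated with the conservation laws*, Tohoku Math. J. 40 (1988).
17. Y.-S. Kwon, J. Meng and A. Vasseur, *$a$-contraction applied to the time-asymptotic stability of weak shocks for a general 1-D viscous system*, arXiv:2611.01258.
18. T.-P. Liu, *Admissible solutions of hyperbolic conservation laws*, Mem. Amer. Math. Soc. 240 (1981).
19. A. Matsumura and K. Nishihara, *On the stability of travelling wave solutions of a one-dimensional model system for compressible viscous gas*, Japan J. Appl. Math. 2 (1985).
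20. Y. Mei and P. Yuan, *Orbital stability and the vanishing viscosity limit for barotropic Navier–Stokes shocks of arbitrary strength*, arXiv:2612.44982.
21. Y. Shizuta and S. Kawashima, *Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation*, Hokkaido Math. J. 14 (1985).
22. A. Szepessy and Z. Xin, *Nonlinear stability of viscous shock waves*, Arch. Ration. Mech. Anal. 122 (1993).
23. A. Szepessy and K. Zumbrun, *Stability of rarefaction waves in viscous media*, Arch. Ration. Mech. Anal. 133 (1996).
24. Z. Xin, Q. Yuan and Y. Yuan, *Asymptotic stability of shock profiles and rarefaction waves under periodic perturbations for 1-d convex scalar viscous conservation laws*, arXiv:1902.09772.
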